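\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\MS}{\mathcal S}
\newcommand{\HH}{\mathscr H}
\newcommand{\WW}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\YY}{\mathcal Y}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\fd}{\mathfrak d}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\ve}{\varepsilon}
\renewcommand{\t}{\mathfrak t}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\title{Rectifiability of all singular strata\\ in noncollapsed Ricci flow limit spaces}
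\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every singular stratum $\MS^k$ of a noncollapsed Ricci flow limit space, in any dimension $n$, is parabolic $k$-rectifiable, and that all tangent flows are $k$-symmetric at $\HH^k$-almost every point of $\MS^k$. This settles a conjecture of Fang and Li. We also bound the $(n-2)$-dimensional Minkowski content of the singular set. As an application, the curvature of a closed Ricci flow of any dimension stays bounded in $L^1$ up to the first singular time. The main new estimate is a splitting theorem whose error is linear in the entropy pinching.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\mathcal M(n,Y,T)$, $n\ge3$, be the class of closed $n$-dimensional Ricci flows on $[-T,0]$ whose pointed Nash entropy is at least $-Y$. Building on Bamler's theory \cite{B1,B2}, Fang and Li \cite{FL1} gave these flows a spacetime distance. They showed that every sequence subconverges to a \textbf{noncollapsed Ricci flow limit space} $(Z,d,\t)$, where $\t$ is the time function. Over $\mathbb I^-=(-0.98T,0]$, this space consists of a regular part $\mathcal R$ and a singular set
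\[
\MS=\MS^{n-2}\supset\dots\supset\MS^1\supset\MS^0 .
\]
A tangent flow is \textbf{$k$-symmetric} if it splits off $\R^k$, or is a static cone splitting off $\R^{k-2}$. The stratum $\MS^k$ consists of the points with no $(k+1)$-symmetric tangent flow. Balls $B(x,r)$ and Hausdorff measures $\HH^k$ refer to $d$.

\begin{defn}[{\cite[Definition 1.1]{FL2}}]
A set is \textbf{horizontally parabolic $k$-rectifiable} if, for every $\ep>0$, it is covered up to an $\HH^k$-null set by countably many measurable pieces which embed bi-Lipschitzly in $\R^k$ and satisfy $|\t(x)-\t(y)|\le\ep^2d(x,y)^2$. It is \textbf{vertically parabolic $k$-rectifiable} if it is covered in the same sense by pieces with time-preserving bi-Lipschitz embeddings in the parabolic space $\R^{k-2}\times\R$. A countable union of sets of these two kinds is \textbf{parabolic $k$-rectifiable}.
\end{defn}

In \cite{FL2}, Fang and Li proved that $\MS^0$ is countable, that the points of $\MS^k$ with a quotient cylindrical tangent flow form a horizontally rectifiable set, and that all strata are rectifiable when $n=4$. In \cite{FL3} they treated cylinders over certain Einstein manifolds. The horizontal results in both papers depend on a {\L}ojasiewicz inequality near the model. Our first theorem needs no assumption on the model or the dimension. It is the Ricci flow counterpart of the theorem of Cheeger, Jiang and Naber \cite{CJN} on Ricci limit spaces.

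\begin{thm}\label{main}
For $1\le k\le n-2$, the stratum $\MS^k$ is parabolic $k$-rectifiable. More precisely, up to an $\HH^k$-null set, $\MS^k=\MS^k_{\rm h}\cup\MS^k_{\rm v}$, where
\begin{enumerate}
\item $\MS^k_{\rm h}$ is horizontally parabolic $k$-rectifiable, and every tangent flow at each of its points splits off $\R^k$;
\item $\MS^k_{\rm v}$ is vertically parabolic $k$-rectifiable, and every tangent flow at each of its points is a static cone splitting off $\R^{k-2}$. This set is empty if $k=1$.
\end{enumerate}
\end{thm}

Let $\MS^{n-2}_{\rm F}$ be the set of singular points having a tangent flow $\R^{n-4}\times(\R^4/\Gamma)\times\R$, with $\Gamma\le\mathrm O(4)$ acting freely on $S^3$. Conjecture 1.4 of \cite{FL2} predicts that this set is vertically rectifiable and that, almost everywhere on it, the negative-time part of the tangent flow is unique. We obtain uniqueness of the whole tangent flow, which goes beyond \cite{FL2} also for $n=4$.

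\begin{thm}\label{conj}
The set $\MS^{n-2}_{\rm F}$ is vertically parabolic $(n-2)$-rectifiable. At $\HH^{n-2}$-almost every point of $\MS$ the tangent flow is unique. It is the shrinking $\R^{n-2}\times S^2$, the shrinking $\R^{n-2}\times\mathbb{RP}^2$, or a static cone $\R^{n-4}\times(\R^4/\Gamma)\times\R$.
\end{thm}

We turn to the quantitative strata $\MS^{\ep,k}_{r_1,r_2}$, recalled in Section \ref{s:prel}. For $N$ as below, \cite{FL2} gives $N(\Sigma)\le Cr^{-k-\ep}$ in general (compare \cite{B2}), and the sharp exponent when $n=4$.

\begin{thm}\label{cover}
Let $1\le k\le n-2$, $0<r<\ep<1/2$, and $z\in Z$ with $\t(z)-2r_0^2\in\mathbb I^-$. Put $\Sigma=\MS^{\ep,k}_{rr_0,\ep r_0}\cap B(z,r_0)$, and let $N(\cdot)$ be the least number of balls of radius $rr_0$ covering a set. With $C$ and $q$ depending only on $n,Y,\ep$:
\begin{enumerate}
\item $N(\Sigma\cap Z_t)\le Cr^{-k}$ for every time $t$;
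\item $N(\Sigma)\le Cr^{-k}$ if $k\ge n-3$;
\item $N(\Sigma)\le Cr^{-k}|\log r|^q$ for every $k$.
\end{enumerate}
\end{thm}

We do not know whether the logarithm in (iii) can be removed for $k\le n-4$. What is missing is control of tangent flows at positive times, where self-similarity is an open problem \cite{LW}.

The top stratum gives bounds for the curvature radius $r_{\Rm}$.

\begin{thm}\label{curv}
For $z$ and $r_0$ as above, $0<r<1$, any $t$, and $C=C(n,Y)$,
\begin{gather*}
\HH^{n-2}(\MS\cap B(z,r_0))\le Cr_0^{n-2},\qquad
\big|\{r_{\Rm}\le rr_0\}\cap B(z,r_0)\big|\le Cr^4r_0^{n+2},\\
\int_{B(z,r_0)\cap\mathcal R_t}r_{\Rm}^{-2}\dd V_t\le Cr_0^{n-2}.
\end{gather*}
In particular, every closed Ricci flow $(M^n,g(t))_{t\in[-T,0)}$ with $T<\infty$ satisfies
\[
\sup_t\int_M|\Rm|\dd V_{g(t)}<\infty,\qquad
\sup_{\lambda>0}\ \lambda^2\int_{-T}^0\mathrm{Vol}_{g(t)}\{|\Rm|\ge\lambda\}\dd t<\infty .
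\]
\end{thm}

The $L^1$ bound was known for $n\le4$ \cite{FL2}, and for Type I flows by Gianniotis and Leskas \cite{GL}. In general only $L^{1-\ep}$ bounds were available \cite{FL1}. The product of $S^2$ with a flat torus shows that $L^1$ cannot be replaced by $L^p$ with $p>1$, nor weak $L^2$ by $L^2$.

\subsection*{Some ingredients in the proofs}

\subsubsection*{A linear splitting estimate}
As in \cite{CJN}, an almost splitting map stays nondegenerate if the splitting errors are summable over scales. The entropy pinching is summable, so one wants an error linear in the pinching. Gianniotis \cite{G} carried out this scheme for Type I flows. In general, conjugate heat kernels based at different points are not comparable, and \cite{FL2} loses a square root in passing between them.

We use a set of points that surrounds the base point $x$. Outside a small exceptional set, space divides into regions, and on each region the kernel of $x$ is dominated by the kernels of enough of these points to span all splitting directions. Each region then has a linear estimate. Hypercontractivity lets us absorb the exceptional set. The result is Theorem \ref{sharp}. Its test functions are the parabolic regularizations of potentials used in \cite{HJ,FL2}.

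\subsubsection*{Holes in place of neck regions}
Where $x$ is not surrounded, the set under study has a hole. Holes satisfy a Carleson packing condition, and we charge the splitting error to them. The same condition controls the oscillation of the time function. This leads to a stopping time argument in the style of David and Semmes \cite{DS}, which we combine with the inductions on scale and on entropy of Naber and Valtorta \cite{NV}.

\subsection*{Organization of the paper}
Section \ref{s:prel} states the results we quote. Section \ref{s:sharp} proves the linear splitting estimate, and Section \ref{s:pack} derives the bi-Lipschitz and packing theorems. Theorems \ref{main} and \ref{conj} are proved in Section \ref{s:rect}, and Theorems \ref{cover} and \ref{curv} in Section \ref{s:vol}.

\section{Preliminaries}\label{s:prel}

\subsection{Heat flow on closed Ricci flows}

Fix a flow in $\mathcal M(n,Y,T)$. The letters $x,y,z,w$ denote spacetime points. The conjugate heat kernel based at $x$ is
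\[
\dd\nu_{x;t}=K_x\dd V_t=(4\pi\tau_x)^{-n/2}e^{-f_x}\dd V_t,\qquad \tau_x=\t(x)-t .
\]
The Wasserstein distance $d^t_{W_1}(\nu_{x;t},\nu_{y;t})$ is nondecreasing in $t$, and
\[
d(x,y)=\inf_t\max\Big\{\sqrt{\max(\t(x),\t(y))-t},\ d^t_{W_1}(\nu_{x;t},\nu_{y;t})\Big\}.
\]
In particular $|\t(x)-\t(y)|\le d(x,y)^2$. Balls of radius $r$ have spacetime volume comparable to $r^{n+2}$, and their time slices have volume at most $Cr^n$ \cite[Propositions 5.35, 5.36]{FL1}. So $d$ is doubling, with a constant depending on $n,Y$.

Let $\NN_x$ and $\WW_x$ be the pointed entropies, and put $\mathcal T_x=\tau_x(\Ric+\na^2f_x)-g/2$. Then $(\tau\NN_x)'=\WW_x$, and hence
\begin{equation}\label{ent}
\WW_x'(\tau)=-\frac2\tau\int|\mathcal T_x|^2\dd\nu_x,\qquad
-2Y\le2\NN_x(2\tau)-\NN_x(\tau)\le\WW_x(\tau)\le\NN_x(\tau)\le0 .
\end{equation}
Here and below we only use $\tau$ with $2\tau\le\t(x)+T$. The scalar curvature then satisfies $\tau R\ge-n/2$. We also have $\int\tau(|\na f_x|^2+R)\dd\nu_x\le n/2$ and $\frac{\rm d}{{\rm d}t}\int R\dd\nu_x=2\int|\Ric|^2\dd\nu_x$. Together with \cite[Theorem 7.1]{B1}, these give
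\begin{equation}\label{basic}
\int\tau|\na f_x|^2\dd\nu_x\le n,\qquad
\int_{\t(x)-\tau}^{\t(x)-\tau'}\!\!\int|\Ric|^2\dd\nu_x\dd t\le\frac n{\tau'},\qquad
f_x\ge-C(n,Y).
\end{equation}

A function is \textbf{caloric} if $\Box\phi=(\partial_t-\Delta)\phi=0$ from some initial time onward. Let $P_{s,t}$ be the heat propagator. For caloric $\phi$ we have $\Box|\na\phi|^2=-2|\na^2\phi|^2$ and $|\na\phi|(\cdot,t)\le P_{s,t}|\na\phi|$. We use four further facts.
\begin{itemize}
\item \emph{Poincar\'e inequality} \cite{HN}: $\mathrm{Var}_{\nu_{x;t}}(h)\le2\tau_x\int|\na h|^2\dd\nu_{x;t}$.
\item \emph{Hypercontractivity} \cite[Theorem 12.1]{B1}: $\|P_{s,t}h\|_{L^p(\nu_{x;t})}\le\|h\|_{L^{p'}(\nu_{x;s})}$ if $1<p'\le p$ and $\frac{\t(x)-s}{\t(x)-t}\ge\frac{p-1}{p'-1}$.
\item \emph{Concentration} \cite[Section 3]{B1}: there is a point $w$ at time $t$, called a center of $\nu_{x;t}$, with $\int\exp(c(n)d_t(w,\cdot)^2/\tau_x)\dd\nu_{x;t}\le2$.
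\item \emph{Wang's Harnack inequality}, in the time-dependent form of \cite{KS}: for $h\ge0$,
\[
(P_{s,t}h(w))^{4/3}\le P_{s,t}(h^{4/3})(w')\exp\big(d_t(w,w')^2/(t-s)\big).
\]
\end{itemize}

A point $x$ is \textbf{$(\delta,r)$-selfsimilar} if $\t(x)-r^2/\delta\in\mathbb I^-$ and $\WW_x(\delta r^2)-\WW_x(r^2/\delta)\le\delta$. We need the static estimate \cite[Theorem 3.6]{FL2}. Suppose that $x$ is $(\bar\delta(n,Y),s)$-selfsimilar, $d(x,y)\le s$, and $a=|\t(x)-\t(y)|\le s^2/100$. Then
\begin{equation}\label{static}
a^2\int_{\t(x)-20s^2}^{\t(x)-s^2/20}\!\!\int|\Ric|^2\dd\nu_x\dd t
\le C(n,Y)s^2\max_{w\in\{x,y\}}\big(\WW_w(s^2/30)-\WW_w(30s^2)\big)^{1/2}.
\end{equation}

\subsection{Limit spaces}

A \textbf{Ricci shrinker space} is a pointed limit, defined for all negative times, whose base point has time $0$ and constant Nash entropy. Every tangent flow is one. We quote the following facts.

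\begin{enumerate}[label=(L\arabic*)]
\item Sequences of pointed flows subconverge. The convergence is smooth on the regular part, including the heat kernels, and the limiting $\nu_{x;t}$ are probability measures on $\mathcal R_t$. The Nash entropy and $r_{\Rm}$ converge \cite[Theorems 1.3, 1.5, Lemmas 7.2, 7.5]{FL1}.
\item The limit at $x_i$ is a Ricci shrinker space exactly when $x_i$ is $(\delta_i,1)$-selfsimilar with $\delta_i\to0$. If there are also $(m,\delta_i,s)$-splitting maps at $x_i$ for a fixed $s$, then the limit splits off $\R^m$ \cite[Lemmas 3.3, 3.4, Proposition 3.11]{FL2}. Such a map consists of $m$ caloric functions with $\iint|\na^2u_j|^2\dd\nu\dd t\le\delta_i$ over $s^2/10\le\tau\le10s^2$, whose gradients are orthonormal on average.
\item If a Ricci shrinker space has points of constant Nash entropy at two times $t<t'$, it coincides with a static cone up to time $t'$ \cite[Lemma D.5, Theorem 7.21, Proposition 7.23]{FL1}. In particular, its tangent flows at times less than $t'$ are static cones.
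\item On a Ricci shrinker space with base point $x$, the regular negative slices are connected and $\mathcal T_x=0$ on them. The flow $\boldsymbol\psi^s$ of $\tau_x(\partial_\t-\na f_x)$ extends to $\{\t\le0\}$. It acts by parabolic dilations with factor $e^{-s/2}$, fixing $x$ and respecting heat kernels \cite[Theorem 1.9, Lemma 7.28, Proposition 7.30]{FL1}.
\item Negative slices of Ricci shrinker spaces are smooth away from codimension four. Hence, by the classification in dimension three, a non-Euclidean one that splits off $\R^{n-3}$ is a quotient cylinder. It is regular for $\t<0$, singular at every point with $\t=0$, and empty for $\t>0$. A static cone splitting off $\R^{n-4}$ is $\R^{n-4}\times(\R^4/\Gamma)\times\R$. See \cite[Theorem 1.9]{FL1} and \cite[Sections 1, 6.1]{FL2}.
\end{enumerate}

A point is \textbf{$(k,\ep,s)$-symmetric} if the space rescaled by $s^{-1}$ at that point is $\ep$-close to a $k$-symmetric Ricci shrinker space, in the sense of \cite[Section 2.2]{FL2}. We call a point \textbf{$(k,\ep)$-singular on $J$} if it is not $(k+1,\ep,s)$-symmetric for any $s\in J$. The set $\MS^{\ep,k}_{r_1,r_2}$ consists of the points with $\t-r_2^2/\ep\in\mathbb I^-$ that are $(k,\ep)$-singular on $[r_1,r_2]$. Each point of $\MS^k$ is $(k,\ep)$-singular on $(0,R]$ for some $\ep,R>0$. We use three consequences of compactness.

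\begin{enumerate}[label=(L\arabic*),start=6]
\item If $x_i$ is $(k,\ep)$-singular on $[\delta_i,1]$ with $\delta_i\to0$, then no tangent flow at the limit point is $(k+1)$-symmetric. Indeed, each such tangent flow is a limit of rescalings at $x_i$ by scales in $[\delta_i,1]$.
\item If $z\in Z$ is $(k,\ep)$-singular on $[r_1,r_2]$ and $x_i\to z$, then $x_i$ is $(k,\ep')$-singular there for large $i$, with $\ep'=\ep'(n,Y,\ep)$. Otherwise a diagonal sequence of spaces, approximating flows and symmetric models would have a common $(k+1)$-symmetric limit.
\item There is $\ep_0=\ep_0(n,Y)$ such that a point with $r_{\Rm}\le s$ is not $(n-1,\ep_0,s)$-symmetric \cite[Theorems 8.13, 8.14]{FL1}.
\end{enumerate}

\section{Sharp splitting maps on Ricci flows}\label{s:sharp}

In this section and the next, the flow is smooth. We fix a large number $\Lambda=\Lambda(n)$. Constants $C_n,c_n$ depend only on $n$, and \emph{not} on $\Lambda$. Constants $C,c$ may depend on $n,Y,\Lambda$ and the parameters $\gamma,\rho,\kappa$ introduced below. We write $\Psi$ for a quantity that tends to $0$ with $\delta$ and $\eta$ when the other parameters are fixed.

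\subsection{Splitting deficits and change of base point}

For caloric functions modulo constants, put $\langle\phi,\psi\rangle_{x;t}=\int\langle\na\phi,\na\psi\rangle\dd\nu_{x;t}$ and
\[
Q_x(\phi;s,t)=\|\phi\|_{x;s}^2-\|\phi\|_{x;t}^2=2\int_s^t\!\!\int|\na^2\phi|^2\dd\nu_x\dd t' .
\]
The \textbf{deficit} of a space $V$ of caloric functions is $\sup_{\phi\in V}Q_x(\phi;s,t)/\|\phi\|^2_{x;s}$. Let $e_m(x;s,t)$ be the infimum of the deficits of $m$-dimensional spaces, with $e_0=0$. Given $x$ and a scale $r$, set $t_l=\t(x)-\Lambda^{2l}r^2$ and
\begin{gather*}
e_m(x,r)=e_m(x;t_4,t_2),\qquad g_m(x,r)=\min\{e_m(x;t_4,t_3),\,e_m(x;t_3,t_2)\},\\
E(x,r)=\WW_x(r^2)-\WW_x(\Lambda^{13}r^2).
\end{gather*}
If $e_m(x,r)\le1/2$, both terms in $g_m(x,r)$ are at most $2e_m(x,r)$. If $g_m(x,r)$ is small, orthonormalization gives an almost splitting map as in (L2), at a scale comparable to $r$.

\begin{lem}\label{lin}
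Suppose $e_{m+1}(x;s,t)\ge\gamma$, and let $V$ be $m$-dimensional with deficit $e\le\gamma/4$. Write $\phi=v+\phi^\perp$ with $v\in V$ and $\phi^\perp\perp V$ for $\langle\cdot,\cdot\rangle_{x;s}$. Then
\[
\|\phi^\perp\|^2_{x;t}\le(1-\gamma/4)\|\phi^\perp\|^2_{x;s},\qquad
\|\phi^\perp\|^2_{x;s}\le8\gamma^{-1}\big(Q_x(\phi;s,t)+e\|\phi\|_{x;s}^2\big).
\]
\end{lem}

\begin{proof}
The form $Q=Q_x(\cdot\,;s,t)$ is nonnegative. If $Q(\phi^\perp)<\frac\gamma4\|\phi^\perp\|_{x;s}^2$, then $V\oplus\R\phi^\perp$ has deficit at most $\gamma/2$, which is impossible. This proves the first inequality. The second follows from $Q(\phi^\perp)\le2Q(\phi)+2Q(v)$.
\end{proof}

\begin{lem}\label{base}
There is $A=A(n)$ such that the following hold if $d(x,y)\le D$ and $\tau=\t(x)-t\ge A^2D^2$.
\begin{enumerate}
\item $\int(K_y/K_x)^p\dd\nu_{x;t}\le1+C_nD^2/\tau\le2$ for $1\le p\le4$, and likewise with $x,y$ exchanged.
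\item $|\phi(y)-\phi(x)|\le C_nD\|\phi\|_{x;t}$ for caloric $\phi$.
\item If $s\le t$ and $\t(x)-s'\ge5(\t(x)-s)$, then
\[
\|\phi\|_{y;s}\le2\|\phi\|_{x;s'},\qquad Q_y(\phi;s,t)\le2Q_x(\phi;s,t)^{1/4}\|\phi\|_{x;s'}^{3/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
At time $t'=\max(\t(x),\t(y))-4D^2$, the two measures are at $W_1$-distance at most $2D$. Concentration gives $\iint\exp(c_nd_{t'}^2/D^2)\dd\nu_x\dd\nu_y\le2$. Integrating the Harnack inequality and using H\"older's inequality, we get for $h\ge0$
\[
\int h\dd\nu_{y;t}\le\Big(\int h^{4/3}\dd\nu_{x;t}\Big)^{3/4}\Big(\iint e^{3d_{t'}^2/(t'-t)}\dd\nu_{x;t'}\dd\nu_{y;t'}\Big)^{1/4}.
\]
By Jensen's inequality the double integral is at most $2^{C_nD^2/\tau}$. Duality gives (i).

It follows that $\|K_y/K_x-1\|^2_{L^2(\nu_x)}\le C_nD^2/\tau$. Since $\phi(y)-\phi(x)=\int(\phi-\phi(x))(K_y/K_x-1)\dd\nu_{x;t}$, the Poincar\'e inequality gives (ii).

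Hypercontractivity gives $\|\na\phi\|_{L^6(\nu_{x;s})}\le\|\phi\|_{x;s'}$. With (i), this proves the first part of (iii). For the second, let $h=P_{s,t}|\na\phi|^2-|\na\phi|^2\ge0$ at time $t$, and take norms with respect to $\nu_{x;t}$. Then
\[
Q_y=\int h\dd\nu_{y;t}\le2\|h\|_2\le2\|h\|_1^{1/4}\|h\|_3^{3/4},\qquad
\|h\|_1=Q_x,\qquad \|h\|_3\le\|\phi\|_{x;s'}^2 .\qedhere
\]
\end{proof}

\subsection{Caloric functions attached to selfsimilar points}

For the rest of the section, $r=1$ and $\t(x)=0$. The points $x,y,y'$ are $(\delta,1)$-selfsimilar and lie in $B(x,1)$, with $\delta$ small. Put $a_y=\t(y)$ and $E(y)=E(y,1)$.

Fix an initial time $t_*\in[2t_6,t_6/2]$. Let $v_y$ solve $\Box v_y=-n/2$ with $v_y=\tau_yf_y$ at $t_*$, and put
\[
\chi_y=v_y-\tau_yf_y,\qquad S_y=\mathcal T_y+\na^2\chi_y,\qquad
\phi_y=v_x-v_y,\qquad h_y=\log(K_y/K_x).
\]
Then $\phi_y$ is caloric, and
\begin{equation}\label{ident}
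\na^2\phi_y=S_x-S_y+a_y\Ric,\qquad
\tau_yh_y=\phi_y+a_yf_x+\chi_y-\chi_x+c_y(t).
\end{equation}
The function $\Box\chi_y$ is Perelman's Harnack quantity, whose gradient is $2\,\mathrm{div}_{f_y}\mathcal T_y$. As in \cite[Lemma 3.1]{FL2}, integration by parts gives
\[
\frac{\rm d}{{\rm d}t}\int|\na\chi_y|^2\dd\nu_y
=-\int\big(4\langle\mathcal T_y,\na^2\chi_y\rangle+2|\na^2\chi_y|^2\big)\dd\nu_y
\le\int\big(4|\mathcal T_y|^2-|\na^2\chi_y|^2\big)\dd\nu_y .
\]
By \eqref{ent}, therefore,
\begin{equation}\label{reg}
\int_{t_*}^t\!\!\int|S_y|^2\dd\nu_y\dd t'+\int|\na\chi_y|^2\dd\nu_{y;t}\le
\begin{cases}CE(y),&t\le t_1,\\ C\delta,&t\le\t(y)-\delta.\end{cases}
\end{equation}
The Poincar\'e inequality for $\nu_y$, H\"older's inequality and Lemma \ref{base}(i) then give
\begin{equation}\label{chi}
\inf_{c\in\R}\|\chi_y-c\|_{L^{4/3}(\nu_{x;t})}\le CE(y)^{1/2}\qquad(t\le t_1).
\end{equation}
Applying \eqref{basic} at $t_*$ and Lemma \ref{base}(iii) to the caloric functions $v_y+nt/2$, we also get
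\begin{equation}\label{bound}
\|\phi_y\|_{w;t_5}\le C(n)\qquad\text{whenever }d(x,w)\le\Lambda^{3/2}.
\end{equation}

For a tensor $S$, write $H[S](w)=\int_{t_5}^{t_2}\int|S|^2\dd\nu_w\dd t$.

\begin{lem}\label{point}
Let $\YY\ni x$ have at most $\Lambda^n$ points, and let $\mathcal E=\sum_{y\in\YY}E(y)$. There is a point $z$ at time $t_1$, with $d(x,z)\le\Lambda^{3/2}$, such that for all $y\in\YY$
\[
H[S_y](z)\le C\mathcal E,\qquad H[\Ric](z)\le C,\qquad a_y^2H[\Ric](z)\le C\mathcal E^{1/2}.
\]
In particular, $Q_z(\phi_y;t_5,t_2)\le C\mathcal E^{1/2}$ and $Q_x(\phi_y;t_4,t_2)\le\Psi$.
\end{lem}

\begin{proof}
By Lemma \ref{base}(i), $\nu_{x;t_1}\{K_y<cK_x\}\le2c$. So there is a set of $\nu_{x;t_1}$-measure at least $1/2$ on which $K_y\ge cK_x$ for all $y\in\YY$, and whose points lie within $C_n\Lambda$ of a center of $\nu_{x;t_1}$. These points satisfy $d(x,\cdot)\le C_n\Lambda$.

By the reproduction formula, the $\nu_{x;t_1}$-integrals of the three quantities over this set obey the stated bounds. This uses \eqref{reg}, \eqref{basic}, and \eqref{static} at boundedly many scales in $[\Lambda^2,\Lambda^5]$, respectively. Chebyshev's inequality gives $z$. The last assertion follows from \eqref{ident}, \eqref{bound} and Lemma \ref{base}(iii).
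\end{proof}

\begin{lem}\label{sep}
We have $c_nd(y,y')\le\|\phi_y-\phi_{y'}\|_{x;t_3}+|a_y-a_{y'}|^{1/2}+\Psi$.
\end{lem}

\begin{proof}
Let $D=d(y,y')$ and $a=a_{y'}-a_y$, and let $\sigma=\sigma(n)$ be small. We may assume that $|a|\le\sigma^2D^2/2$ and $D\ge\delta^{1/8}$. Put $K=K_y$, $K'=K_{y'}$, and
\[
J(t)=\int\frac{KK'}{K+K'}\dd V_t=\frac12-\frac14\int\frac{(K-K')^2}{K+K'}\dd V_t .
\]
By Lemma \ref{base}(i), $J\ge3/8$ when $\tau_y=A^2D^2$. When $\tau_y=\sigma^2D^2$, we have $J\le1/4$. Otherwise the two measures would share mass $1/4$, and concentration would give $D\le C_n\sigma D$.

The conjugate heat equation gives
\[
|J'|=2\int\frac{K^2K'^2}{(K+K')^3}\Big|\na\log\frac{K'}K\Big|^2\dd V_t
\le2\int\Big|\na\log\frac{K'}K\Big|^2\min(K,K')\dd V_t .
\]
Insert the second identity of \eqref{ident} for the pair $y,y'$, and integrate over $\sigma^2D^2\le\tau_y\le A^2D^2$. Using \eqref{basic}, \eqref{reg} and the monotonicity of $\|\cdot\|_{y;t}$, we obtain
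\[
1\le C_nD^{-2}\|\phi_y-\phi_{y'}\|^2_{y;t_2}+C_nD^{-4}a^2+C\delta D^{-2}.
\]
Lemma \ref{base}(iii) completes the proof.
\end{proof}

\begin{lem}\label{thick}
There is $C_*=C_*(n)\ge1$ with the following property. Let $0<\rho<1$, let $\delta\le\delta(n,Y,\rho)$, and let $X$ be a set of $(\delta,1)$-selfsimilar points in $B(x,1)$. Suppose $X$ is not a union of at most $C_*\rho^{1-k}$ sets of diameter at most $C_*\rho$. Let either $m=k-2\ge0$, or $m=k$ and $|a_y|\le\rho^2$ on $X$.

Then some $m$ of the functions $\phi_y$, $y\in X$, span a space with a $\langle\cdot,\cdot\rangle_{x;t_3}$-orthonormal basis whose coefficients are at most $C$. In particular $e_m(x,1)\le\Psi$.
\end{lem}

\begin{proof}
Choose functions $\phi_y$ successively, each at distance at least $\rho$ from the span of the previous ones. If $m$ can be chosen, we are done by \eqref{bound} and Lemma \ref{point}.

Otherwise all $\phi_y$ lie within $\rho$ of a bounded part of an $(m-1)$-dimensional space. So $X$ splits into $C(n)\rho^{1-m}$ classes on which $\|\phi_y-\phi_{y'}\|_{x;t_3}\le4\rho$. If $m=k-2$, split each class further into $3\rho^{-2}$ classes on which time varies by at most $\rho^2$. By Lemma \ref{sep}, the classes have diameter at most $C_n\rho$. This contradicts the hypothesis.
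\end{proof}

\subsection{The linear estimate}

\begin{defn}
A caloric map $u=(u_1,\dots,u_m)$ is an \textbf{$\eta$-frame at $(x,r)$} if, for all $\xi\in\R^m$,
\[
\tfrac14|\xi|\le\|\xi\cdot u\|_{x;t_2}\le\|\xi\cdot u\|_{x;t_4}\le3|\xi|,\qquad
Q_x(\xi\cdot u;t_4,t_2)\le\eta|\xi|^2 .
\]
It has \textbf{gap $\gamma$} if $g_{m+1}(x,r)\ge\gamma$.
\end{defn}

\begin{prop}\label{coord}
Let $u$ be an $\eta$-frame at $(x,1)$ with gap $\gamma$. Put $b_y=\langle\phi_y,u\rangle_{x;t_3}\in\R^m$ and $D=d(x,y)$. Then
\[
|u(y)-u(x)-2b_y|\le C_n\Lambda^{-1}D+\Psi,\qquad
c_nD\le|u(y)-u(x)|+|a_y|^{1/2}+\Psi .
\]
\end{prop}

\begin{proof}
Work at time $t_3$, with $\nu=\nu_{x;t_3}$, $\tau=\Lambda^6$, $h=h_y$ and $u(x)=0$. By Lemma \ref{base}(i), both $\int e^{2h}\dd\nu$ and $\int e^{-h}\dd\nu$ are at most $1+C_nD^2/\tau$. Also $\int e^h\dd\nu=1$ and $h^2\le e^h+e^{-h}-2$. Hence $\zeta=e^h-1-h\ge0$ satisfies
\[
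\|\zeta\|_1\le C_nD^2/\tau,\qquad \|\zeta\|_2\le C_nD/\sqrt\tau,\qquad \|\zeta\|_{4/3}\le C_n(D/\sqrt\tau)^{3/2}.
\]
Hypercontractivity and the Poincar\'e inequality give $\|u\|_4\le C_n\sqrt\tau$. Using \eqref{ident}, \eqref{chi} and $\mathrm{Var}_\nu(f_x)\le2n$, we find
\[
u(y)=\int ue^h\dd\nu=\frac1{\tau_y}\int u\phi_y\dd\nu+O(C_n\Lambda^{-3/2}D+\Psi).
\]

The form $\mathcal P(\phi,\psi)=2\tau\langle\phi,\psi\rangle_{x;t_3}-\mathrm{Cov}_\nu(\phi,\psi)$ is nonnegative, by the Poincar\'e inequality. Since $\mathrm{Var}_\nu(u_i)=2\int_{t_3}^0\|u_i\|^2_{x;t}\dd t$, we have $\mathcal P(u_i,u_i)\le2\tau(\eta+9\Lambda^{-2})$. The Cauchy--Schwarz inequality for $\mathcal P$ now gives
\[
|u(y)-2b_y|\le C_n\Lambda^{-1}(\|\phi_y\|_{x;t_3}+D)+\Psi .
\]
By Lemmas \ref{lin} and \ref{point}, $\phi_y$ is within $\Psi$ of the span of $u$. So $\|\phi_y\|_{x;t_3}\le4|b_y|+\Psi$. Moreover $|u(y)|\le C_nD$ by Lemma \ref{base}(ii). For large $\Lambda$ these bounds give $\|\phi_y\|_{x;t_3}\le C_nD+\Psi$, and hence the first assertion. The second then follows from Lemma \ref{sep}.
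\end{proof}

To a frame we associate a model space $\X$, a map $\Phi$ and a number $\iota$, in one of two ways:
\[
\textbf{horizontal: }\ \X=\R^m,\ \Phi=u,\ \iota=1;\qquad
\textbf{vertical: }\ \X=\R^m\times\R,\ \Phi=(u,\t),\ \iota=0 .
\]
In the vertical case $\X$ carries the metric defined by $|(\xi,t)|=|\xi|+|t|^{1/2}$.

\begin{thm}[Sharp splitting]\label{sharp}
Let $u$ be an $\eta$-frame at $(x,1)$ with gap $\gamma$, where $\delta,\eta\le c(n,Y,\gamma)$. Let $\YY\ni x$ be a set of at most $\Lambda^n$ points of $B(x,1)$ that are $(\delta,1)$-selfsimilar. Suppose that every point of $B_\X(\Phi(x),\Lambda^{-1/4})$ is within $\Lambda^{-1/2}$ of $\Phi(\YY)$. Then
\[
e_m(x,1)\le C(n,Y,\gamma)\,\ve^2,\qquad\text{where}\quad \ve^2=\sum_{y\in\YY}\big(E(y)+\iota a_y^2\big).
\]
\end{thm}

\begin{proof}
We may assume that $m\ge1$ and that $\ve$ is small.

\textbf{Step 1: test functions for each direction.} Let $\xi\in\R^m$ be a unit vector, let $\mathbf e_i$ be the standard basis, and put $\varrho=\Lambda^{-1/4}$. Consider the points $\varrho\xi/4$ and $\varrho(2\xi+\mathbf e_i)/8$ for $1\le i\le m$. In the vertical case, place them at time $\varrho^2/16$ and add the point $(\varrho\xi/4,\varrho^2/4)$. For each of these points choose $y\in\YY$ with $\Phi(y)-\Phi(x)$ within $\varrho^2$ of it. Call the resulting set $I=I(\xi)$.

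By Proposition \ref{coord}, $2b_y$ is within $2\varrho^2$ of the prescribed spatial position. Hence, for $y\in I$,
\begin{equation}\label{sign}
b_y\cdot\xi\ge0,\qquad\text{and $a_y\ge0$ in the vertical case.}
\end{equation}
The differences of the vectors $b_y$, or of $(b_y,a_y)$ in the vertical case, contain a uniformly independent basis. So there are functions $\psi_i^I=\sum_{y\in I}c_{iy}\phi_y$, with $|c_{iy}|\le C$, such that $\sum_yc_{iy}b_y=\mathbf e_i$, and also $\sum_yc_{iy}a_y=0$ in the vertical case. By \eqref{ident},
\begin{equation}\label{test}
\langle\psi_i^I,u_j\rangle_{x;t_3}=\delta_{ij},\qquad
|\na^2\psi_i^I|^2\le C\sum_{y\in I\cup\{x\}}|S_y|^2+C\ve^2|\Ric|^2 .
\end{equation}
Fix one of these maps and call it $\psi$, normalized by $\psi(x)=0$. The first identity gives $\|\xi\cdot\psi\|_{x;t_3}\ge|\xi|/3$.

\textbf{Step 2: the test functions agree to order $\ve$.} Let $z$ be the point from Lemma \ref{point}. We claim that $e_{m+1}(z;t_5,t_2)\ge c\gamma^4$. Indeed, suppose $Q_z(\phi;t_5,t_2)\le\sigma\|\phi\|_{z;t_5}^2$ with $\sigma\le1/2$. Lemma \ref{base}(iii) gives
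\[
\|\phi\|_{x;t_3}^2\ge\tfrac18\|\phi\|^2_{z;t_5},\qquad
Q_x(\phi;t_3,t_2)\le16\sigma^{1/4}\|\phi\|^2_{x;t_3},
\]
and the claim follows from the gap at $x$.

By \eqref{test} and Lemma \ref{point}, $Q_z(\psi_i^I;t_5,t_2)\le C\ve^2$. Also $\|\xi\cdot\psi\|_{z;t_5}\ge|\xi|/6$. Apply Lemma \ref{lin} at $z$ to the span of $\psi$, and return to $x$ by Lemma \ref{base}(iii). The coefficients of the nearest element of the span are found by pairing with $u$. We obtain
\[
\big\|\phi-\langle\phi,u\rangle_{x;t_3}\cdot\psi\big\|_{x;t_4}^2\le C\big(Q_z(\phi;t_5,t_2)+\ve^2\big)
\quad\text{whenever }\|\phi\|_{z;t_5}\le C.
\]
In particular, for all $I$ and all $y\in\YY$,
\begin{equation}\label{close}
\|\psi_i^I-\psi_i\|_{x;t_4}\le C\ve,\qquad \|\phi_y-b_y\cdot\psi\|_{x;t_4}\le C\ve^{1/2}.
\end{equation}

\textbf{Step 3: domination of the heat kernel.} Work at time $t_1$, with $\nu=\nu_{x;t_1}$. Since $f_x$ is bounded below and has bounded mean, $\|f_x\|_{L^1(\nu)}\le C$. By \eqref{ident}, \eqref{chi}, \eqref{close} and the Poincar\'e inequality,
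\[
\tau_yh_y=b_y\cdot\psi+(1-\iota)a_yf_x+c_y'+R_y,\qquad \|R_y\|_{L^1(\nu)}\le C\ve^{1/2},
\]
with constants $c_y'$. These are bounded, because all the other terms are bounded in $L^1(\nu)$. The set $\Omega_0=\{\max_y|R_y|>1\}$ has $\nu(\Omega_0)\le C\ve^{1/2}$.

Take $w\notin\Omega_0$, and choose $\xi$ so that $\psi(w)$ is a nonnegative multiple of $\xi$. By \eqref{sign} and $f_x\ge-C$, we have $h_y(w)\ge-C$ for every $y\in I(\xi)$. So the complement of $\Omega_0$ is covered by the boundedly many sets
\[
\Omega_I=\{K_x\le CK_y\ \text{for all }y\in I\}.
\]

\textbf{Step 4: absorption.} Fix $i$, and put $F(w)=\int_{t_4}^{t_2}\int|\na^2\psi_i|^2\dd\nu_w\dd t$. This function is nonnegative and caloric after time $t_2$. Its value $F(x)=\int F\dd\nu$ is the quantity to be bounded.

On $\Omega_I$, write $\psi_i=\psi_i^I+(\psi_i-\psi_i^I)$. By \eqref{test}, \eqref{basic} and the reproduction formula,
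\[
\int_{\Omega_I}F\dd\nu\le\|\psi_i-\psi_i^I\|^2_{x;t_4}+C\sum_{y\in I\cup\{x\}}\int H[S_y]\dd\nu_{y;t_1}+C\ve^2\le C\ve^2,
\]
where the last step uses \eqref{close} and \eqref{reg}.

At time $t_2$ we have $F\le P_{t_4,t_2}|\na\psi_i|^2$. So $\|F\|_{L^2(\nu_{x;t_2})}\le\|\psi_i\|^2_{x;t_5}\le C$ by hypercontractivity. Using hypercontractivity again, and then interpolating between $L^1$ and $L^2$,
\[
\|F\|_{L^2(\nu)}\le\|F\|_{L^{16/15}(\nu_{x;t_2})}\le CF(x)^{7/8}.
\]
Thus $\int_{\Omega_0}F\dd\nu\le CF(x)^{7/8}\ve^{1/4}\le\frac12F(x)+C\ve^2$. Adding the contributions gives $F(x)\le C\ve^2$. Hence the span of $\psi$ has deficit at most $C\ve^2$ on $[t_4,t_2]$.
\end{proof}

\section{Nondegeneration and packing}\label{s:pack}

Let $\DD=\{\Lambda^{-j}:j\ge0\}$. Sums over $r$ are taken over $\DD$.

\subsection{Gaps and nondegeneration}

\begin{lem}\label{gap}
Given $\ep,\rho>0$, there is $\gamma=\gamma(n,Y,\ep,\rho)>0$ such that the following holds for $\delta\le\gamma$. Let $x$ and $y$ be $(\delta,r)$-selfsimilar and $(k,\ep)$-singular on $[\delta r,r]$. Then $g_{k+1}(x,r)\ge\gamma$. If $d(x,y)\le r$ and $|\t(x)-\t(y)|\ge\rho^2r^2$, then also $g_{k-1}(x,r)\ge\gamma$.
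\end{lem}

For $k=1$ this says that there is no such pair $x,y$.

\begin{proof}
Suppose not. Take $r=1$, let $\gamma,\delta\to0$, and pass to a limit. By (L2) it is a Ricci shrinker space. In the first case it splits off $\R^{k+1}$, and so do its tangent flows at the base point. In the second case it splits off $\R^{k-1}$, and by (L3) its tangent flows at the earlier of the two limit points are static cones. Both conclusions contradict (L6).
\end{proof}

\begin{lem}\label{nondeg}
Suppose $e_m(x,r)\le\eta\le\gamma/100$ and $g_{m+1}(x,r)\ge\gamma$ for all $r\in\DD\cap[r_*,1]$. Let $\phi$ be caloric, with $\|\phi\|_{x;t_4}\le3$ and $Q_x(\phi;t_4,t_2)\le\eta$ at scale $1$. Let $q(r)$ denote $Q_x(\phi;t_3,t_2)$ at scale $r$. Then
\[
\max_{r\ge r_*}q(r)\le C\eta,\qquad \sum_{r\ge r_*}q(r)\le C\eta+C\sum_{r\ge r_*}e_m(x,r).
\]
\end{lem}

\begin{proof}
Let $\|\cdot\|_j$ be the norm at time $\t(x)-\Lambda^{6-2j}$. Choose an $m$-dimensional space $V_j$ whose deficit $e_j$, between $\|\cdot\|_{j-1}$ and $\|\cdot\|_{j+1}$, is arbitrarily close to $e_m(x,\Lambda^{-j})$. Put $\alpha_j=\mathrm{dist}_j(\phi,V_j)$, and write $\phi=v+\phi^\perp$ with respect to $V_j$ and $\|\cdot\|_j$.

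Between $\|\cdot\|_j$ and $\|\cdot\|_{j+1}$, the spaces $V_j$ and $V_{j+1}$ have deficits at most $2e_j$ and $e_{j+1}$. Lemma \ref{lin} gives
\[
\alpha_{j+1}\le\|\phi^\perp\|_{j+1}+\mathrm{dist}_j(v,V_{j+1})\le(1-\gamma/8)\alpha_j+C(e_j+e_{j+1})^{1/2},
\]
and also $\alpha_0^2\le C\eta$. Summing the geometric series, we get $\max\alpha_j^2\le C\eta$ and $\sum\alpha_j^2\le C\eta+C\sum e_j$. Finally, $q(\Lambda^{-j})\le2\alpha_j^2+Ce_j$.
\end{proof}

\subsection{Large bi-Lipschitz pieces}

\begin{defn}
A finite family $\FF$ of pairs $(x,r_x)$, with $r_x\in\DD$ and mutual distances less than $1$, is \textbf{$(k,\ep,\delta)$-admissible} if each $x$ is $(k,\ep)$-singular on $[\delta r_x,1]$, and
\[
\t(x)-1/\delta\in\mathbb I^-,\qquad \WW_x(\delta r_x^2)-\WW_x(1/\delta)\le\delta .
\]
\end{defn}

We write $x$ for the pair $(x,r_x)$. If $\mu$ is a measure on $\FF$, then $\mu_r$ is its restriction to $\{r_x\le r\}$. The type $m=k$ below is horizontal, and the type $m=k-2\ge0$ is vertical. In both cases, balls of radius $s$ in $\X$ have Lebesgue measure $cs^k$.

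\begin{thm}\label{piece}
For $\theta>0$ there is $\rho=\rho(n,\theta)\in\DD$, with $\rho\le\Lambda^{-2}$, such that the following holds whenever $\delta\le\delta(n,Y,\ep,\theta)$. Let $\FF$ be $(k,\ep,\delta)$-admissible, and let $\mu$ be a measure on $\FF$ with
\begin{equation}\label{growth}
\mu_r(B(y,r))\le r^k\qquad\text{for all $y$ and all $r>0$.}
\end{equation}
Then there are $m\in\{k,k-2\}$, a caloric map $u$ to $\R^m$, and $G\subset\{r_x\le\rho\}$ such that:
\begin{enumerate}
\item $\mu_\rho(\FF\setminus G)\le\theta$;
\item $u$ is a $\Psi$-frame at $(x,r)$ for all $x\in G$ and all $r\in\DD$ with $r\ge r_x/\rho$;
\item $|\Phi(x)-\Phi(y)|\le C_nd(x,y)$ for $x\in G$ and $y\in B(x,1)$, and
\[
d(x,y)\le C_n\big(|\Phi(x)-\Phi(y)|+r_x+r_y\big)\qquad\text{for }x,y\in G.
\]
\end{enumerate}
If $\t$ varies by less than $\rho^2$ on $\FF$, then $m=k$.
\end{thm}

\begin{proof}
We choose $\kappa=\kappa(n,\theta)$ in Step 3. Then we choose $\rho$, then $\gamma$ by Lemma \ref{gap}, and finally $\delta$.

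\textbf{Step 1: heavy scales.} For $r\in\DD$ with $r\ge r_x$, call $(x,r)$ \emph{heavy} if $\mu_{\rho r}(B(x,r))\ge\kappa r^k$, and \emph{light} otherwise. By \eqref{growth}, a union of $C_*\rho^{1-k}$ sets of diameter $C_*\rho r$ has $\mu_{\rho r}$-measure at most $C(n)\rho r^k$. This is less than $\kappa r^k$ for small $\rho$. So Lemmas \ref{thick} and \ref{gap} assign to every heavy pair a type $m$ with
\begin{equation}\label{type}
e_m(x,r)\le\Psi,\qquad g_{m+1}(x,r)\ge\gamma .
\end{equation}
The type is $k$ if every $y\in\FF\cap B(x,r)$ with $r_y\le r$ satisfies $|\t(y)-\t(x)|<\rho^2r^2$, and it is $k-2$ otherwise. The interval $[t_3,t_2]$ at scale $r$ is the interval $[t_4,t_3]$ at scale $r/\Lambda$. Hence \eqref{type} forces two consecutive heavy scales at $x$ to have the same type.

If $\mu_\rho(\FF)<\kappa$, take $G=\emptyset$. Otherwise every $(x,1)$ is heavy. Choose $x_0$ whose type $m$ at scale $1$ is largest, and let $u$ be the orthonormal basis from Lemma \ref{thick} at $x_0$. Its components are bounded combinations of differences $v_y-v_{y'}$. So Lemma \ref{point}, applied at any $x\in\FF$, shows that $Q_x(u_i;t_4,t_2)\le\Psi$. By Lemma \ref{base}(iii),
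\begin{equation}\label{top}
\tfrac13|\xi|\le\|\xi\cdot u\|_{x;t_2}\le\|\xi\cdot u\|_{x;t_4}\le3|\xi|\qquad\text{at scale $1$, for all }x\in\FF .
\end{equation}
In particular, all $(x,1)$ have type $m$. The Lipschitz bound in (iii) holds for every $x\in\FF$, by Lemma \ref{base}(ii).

\textbf{Step 2: stopping.} Let $s_x$ be the least $s\in\DD\cap[r_x,1]$ with the following property. For every $r\in\DD\cap[s,1]$, the pair $(x,r)$ is heavy, and $\|\xi\cdot u\|_{x;t_2}\ge|\xi|/4$ at scale $r$ for all $\xi$. By Lemma \ref{nondeg}, $u$ is a $\Psi$-frame with gap $\gamma$ at $(x,r)$ for all $r\in\DD\cap[s_x,1]$.

Given $x,y\in\FF$, let $r\in\DD$ be least with $r>d(x,y)$ and $r\ge\max(s_x,r_y)$. Then $r\le\Lambda d(x,y)+s_x+r_y$. In the horizontal case, $|\t(x)-\t(y)|^{1/2}<\rho r$ by Step 1. So in both cases Proposition \ref{coord} gives $c_nd(x,y)\le|\Phi(x)-\Phi(y)|+2\rho r$. For small $\rho$, it follows that
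\begin{equation}\label{BL}
d(x,y)\le C_n\big(|\Phi(x)-\Phi(y)|+\rho s_x+\rho r_y\big).
\end{equation}
The set $G=\{x:r_x\le\rho,\ s_x\le r_x/\rho\}$ therefore satisfies (ii) and (iii).

If $r_x\le\rho$ and $x\notin G$, then $s_x'=s_x/\Lambda\ge r_x/\rho$. Either $(x,s_x')$ is light, or it is heavy and the lower bound on $u$ fails at scale $s'_x$. We call $x$ a \emph{light stop} or a \emph{degenerate stop} accordingly.

\textbf{Step 3: light stops.} Go through the light stops in order of decreasing $s_x'$. Select a point whenever it lies in no ball $B(x_i,s_i')$ about a point already selected. Then $d(x_i,x_j)\ge\max(s_i',s_j')$. By \eqref{BL}, with $\rho$ small, the balls $B_\X(\Phi(x_i),c_ns_i')$ are disjoint. They lie in a bounded set, so $\sum(s_i')^k\le C_0(n)$.

Each light stop $y$ lies in some $B(x_i,s_i')$ with $r_y\le\rho s_y'\le\rho s_i'$. So the light stops have total measure at most $\kappa C_0$. We choose $\kappa\le\theta$ with $\kappa C_0\le\theta/2$.

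\textbf{Step 4: two Carleson estimates.} Define
\[
\fd(p)=\min_{y\in\FF}\big(|p-\Phi(y)|+s_y\big)\quad(p\in\X),\qquad \ell_y=\fd(\Phi(y))+r_y\le2s_y .
\]
The function $\fd$ is positive and $1$-Lipschitz. We claim that
\begin{equation}\label{img}
\mu\{y:\ell_y\le s,\ |\Phi(y)-p|\le s\}\le Cs^k .
\end{equation}
Indeed, pick one such $y$ and a minimizer $y^*$ for $\fd(\Phi(y))$. By \eqref{BL}, the whole set lies in $B(y^*,Cs)$, and \eqref{growth} applies.

For dyadic $s\in[\ell_y,C]$, put $\omega(y,s)=s^{-k-1}\int_{B_\X(\Phi(y),s)}\fd$. On this ball $\fd\le2s$. By Fubini's theorem and \eqref{img},
\begin{equation}\label{car1}
\int\sum_s\omega(y,s)\dd\mu(y)\le C\int_{B_\X(\Phi(x_0),C)}\fd(p)\sum_{s\ge\fd(p)/2}s^{-1}\dd p\le C .
\end{equation}

In the horizontal case, put $\bar a(x,r)=r^{-k-2}\int_{B(x,r)}|\t(y)-\t(x)|\dd\mu_r(y)$. In the vertical case, put $\bar a=0$. We claim that
\begin{equation}\label{car2}
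\int\sum_{r\ge s_x}\bar a(x,r)\dd\mu(x)\le C .
\end{equation}
In the horizontal case, take a Whitney partition of unity $\varphi_i$ on $\R^k$, subordinate to balls $B(p_i,\fd(p_i)/10)$. Let $y_i$ be a minimizer for $\fd(p_i)$, and put $\vartheta=\sum\varphi_i\t(y_i)$. By \eqref{BL} and $|\t(y)-\t(y')|\le d(y,y')^2$,
\[
|\na\vartheta|\le C\fd,\qquad |\vartheta-\t(y)|\le C\ell_y^2\quad\text{on }B(\Phi(y),2\ell_y).
\]
By the Euclidean Poincar\'e inequality, the mean of $\vartheta$ on $B(\Phi(y),s)$ differs by at most $Cs^2\omega(y,s)$ from its mean on any sub-ball of half the radius.

If $s_x,r_y\le r$ and $d(x,y)<r$, then $\ell_x$, $\ell_y$ and $|\Phi(x)-\Phi(y)|$ are at most $Cr$. Telescoping the means gives
\[
|\t(x)-\t(y)|\le C\big(\Theta(x,r)+\Theta(y,r)\big),\qquad
\Theta(y,r)=\ell_y^2+\sum_{\ell_y\le s\le Cr}s^2\omega(y,s).
\]
By \eqref{growth}, the left side of \eqref{car2} is thus at most
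\[
C\int\sum_{r\ge\ell_y/C}r^{-2}\Theta(y,r)\dd\mu(y)\le C\int\Big(1+\sum_s\omega(y,s)\Big)\dd\mu(y).
\]
Since $\mu(\FF)\le1$, the claim follows from \eqref{car1}.

\textbf{Step 5: degenerate stops.} Let $r\ge s_x$. Call $(x,r)$ \emph{filled} if $\fd\le r/\Lambda$ on $B_\X(\Phi(x),\Lambda^{-1/4}r)$. If it is not filled, then $\omega(x,s)\ge c$ for the dyadic $s\in[2r,4r)$. By \eqref{type} and \eqref{car1}, such pairs contribute at most $\Psi$ to $\int\sum_{r\ge s_x}e_m(x,r)\dd\mu(x)$.

Suppose $(x,r)$ is filled, and put $\bar E(x,r)=r^{-k}\int_{B(x,r)}E(y,r)\dd\mu_r(y)$. For each $p$ in an $r/\Lambda$-net of $B_\X(\Phi(x),\Lambda^{-1/4}r)$, let $y_p$ be a minimizer for $\fd(p)$. Then $(y_p,r/\Lambda)$ is heavy, and $B(y_p,r/\Lambda)\subset B(x,r)$ by \eqref{BL}. By Chebyshev's inequality, this ball contains some $y\in\FF$ with
\[
r_y\le r,\qquad E(y,r)\le C\bar E(x,r),\qquad \iota|\t(y)-\t(x)|\le Cr^2\bar a(x,r).
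\]
Also $|\Phi(y)-p|\le C_nr/\Lambda$. These points, together with $x$, satisfy the hypothesis of Theorem \ref{sharp} at scale $r$. Combining that theorem with \eqref{type}, we get
\[
e_m(x,r)\le CE(x,r)+C\bar E(x,r)+\min(\Psi,C\bar a^2)\le CE(x,r)+C\bar E(x,r)+\Psi\,\bar a(x,r).
\]

Admissibility gives $\sum_{r\ge r_y}E(y,r)\le7\delta$ for each $y$. By Fubini's theorem, \eqref{growth} and \eqref{car2}, we conclude that
\[
\int\sum_{r\ge s_x}e_m(x,r)\dd\mu(x)\le\Psi .
\]
At a degenerate stop, some $\|\xi\cdot u\|^2$ with $|\xi|=1$ drops from at least $1/9$ to less than $1/16$, by \eqref{top}. Apply Lemma \ref{nondeg} with $r_*=s_x'$. Since $e_m(x,s_x')\le\Psi$, it gives $\sum_{r\ge s_x}e_m(x,r)\ge c$. So the degenerate stops have measure at most $\Psi\le\theta/2$. This proves (i).
\end{proof}

A subfamily of diameter less than $R\in\DD$, with radii at most $R$, is again admissible after rescaling by $R^{-1}$. So the theorem applies at each scale $R$. This allows us to remove hypothesis \eqref{growth}.

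\begin{cor}\label{pack}
Let $\theta=\frac12(2\Lambda)^{-n}$ and $\delta\le\delta(n,Y,\ep)$. Let $\FF$ be $(k,\ep,\delta)$-admissible, and assume that members with equal radius $r$ are $r$-separated. Suppose that, whenever Theorem \ref{piece} is applied to a subfamily at a scale $R$, the resulting set satisfies $\sum_Gr_x^k\le LR^k$. Then
\[
\sum_\FF r_x^k\le C(n,Y)(L+1).
\]
If all radii are equal, the supposition holds with $L=C(n,Y)$.
\end{cor}

\begin{proof}
Let $D<\infty$ be the least constant for which $\mu=D^{-1}\sum r_x^k\delta_x$ satisfies \eqref{growth}. Given a ball $B(y,r)$, choose $R\in\DD$ with $2r\le R\le2\Lambda r$ if $r\le1/2$, and $R=1$ otherwise. The members in this ball with radius in $(\rho R,R]$ are boundedly many, by doubling. So Theorem \ref{piece} gives
\[
\sum_{x\in B(y,r),\ r_x\le r}r_x^k\le(\theta D+L+C)R^k\le\big(\tfrac12D+C(L+1)\big)r^k .
\]
Hence $D\le C(L+1)$.

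If all radii equal $r$, then (iii) and doubling show that the balls $B_\X(\Phi(x),r)$, $x\in G$, have bounded overlap. They lie in a ball of radius $C_nR$, which proves the last assertion.
\end{proof}

\section{Rectifiability of the singular strata}\label{s:rect}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: pieces of finite measure.} Fix $\ep$, and take $\ep'$ from (L7). Let $\delta=\delta(n,Y,\ep')$ be small enough for Corollary \ref{pack} and for Step 2. For $R>0$, consider the points $z$ which are $(k,\ep)$-singular on $(0,R]$ and satisfy
\[
\t(z)-4R^2/\delta\in\mathbb I^-,\qquad \NN_z(\tau)-\NN_z(2R^2/\delta)\le\delta/4\quad\text{for all }0<\tau\le2R^2/\delta .
\]
Let $\mathcal A$ be the closure of a part of this set with diameter less than $R/2$. The Nash entropy is monotone and bounded, so countably many such compact sets cover $\MS^k$.

Rescale by any scale at most $R$. By (L1), (L7) and \eqref{ent}, each finite subset of $\mathcal A$ with diameter less than $1$ is a limit of $(k,\ep',\delta)$-admissible families in the approximating flows, with any prescribed radii. By Corollary \ref{pack}, $r$-separated subsets of $\mathcal A$ have at most $C(R/r)^k$ points. Thus $\HH^k(\mathcal A)<\infty$.

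\textbf{Step 2: bi-Lipschitz subsets.} Let $\mathcal A'\subset\mathcal A$ be compact, with $\HH^k(\mathcal A')>0$. The upper $k$-density of a set of finite measure lies in $[2^{-k},1]$ almost everywhere \cite[2.10.19]{F}. Pass to a compact subset on which the upper bound holds uniformly at small scales, up to a factor $2$. Then rescale at a point where the lower bound holds. We obtain a measure $\mu_0$, a multiple of $\HH^k$ restricted to a compact subset of $\mathcal A'$ with diameter at most $1/2$, such that
\[
\mu_0(Z)\ge c_1(n),\qquad \mu_0(B(y,r))\le(r/4)^k\quad\text{for all }y,r.
\]

Given $r_*\in\DD$, partition its support into finitely many cells of diameter less than $r_*$. Move the mass of each cell to one of its points. Lift these points, all with radius $r_*$, to a flow far along the approximating sequence. The lifted measure satisfies \eqref{growth}, so Theorem \ref{piece} applies with $\theta=c_1/2$.

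Let $r_*\to0$ along a subsequence on which $m$ is constant. After a translation of $u$, the graphs of $\Phi|_G$ subconverge in the Hausdorff sense. By (iii), the limit is the graph of a bi-Lipschitz map $\Phi:G\to\X$ on a compact set $G\subset\mathcal A'$. This map preserves time in the vertical case. By (i), $\mu_0(G)\ge c_1/2$.

By exhaustion, countably many such sets $G$ cover almost all of $\mathcal A$. By Egorov's theorem, we may also assume that $\NN_y(\tau)$ converges uniformly on each $G$ as $\tau\to0$. Discard the $\HH^k$-null set of $z\in G$ for which $\Phi(z)$ is not a Lebesgue density point of $\Phi(G)$. Let $\MS^k_{\rm h}$ and $\MS^k_{\rm v}$ consist of the remaining points of $\MS^k$ in horizontal and in vertical sets $G$.

\textbf{Step 3: the time function on horizontal sets.} Let $z$ be a remaining point of a horizontal set $G$, and fix an integer $N$. For $y\in G$ close to $z$, divide the segment from $\Phi(z)$ to $\Phi(y)$ into $N$ equal parts. By density, each division point is within $|\Phi(y)-\Phi(z)|/N$ of $\Phi(G)$. Summing the bound $|\t(w)-\t(w')|\le d(w,w')^2$ along the resulting chain gives $|\t(y)-\t(z)|\le Cd(y,z)^2/N$. Hence
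\begin{equation}\label{flat}
|\t(y)-\t(z)|=o(d(y,z)^2)\qquad\text{as }y\to z\text{ in }G .
\end{equation}
Given $\ep''>0$, let $G_j$ be the closed set of $z\in G$ such that $|\t(y)-\t(z)|\le\ep''d(y,z)^2$ for all $y\in G\cap B(z,1/j)$. These sets cover almost all of $G$. Cutting $G_j$ into pieces of diameter less than $1/j$ proves that $\MS^k_{\rm h}$ is horizontally rectifiable. The set $\MS^k_{\rm v}$ is vertically rectifiable by Step 2.

\textbf{Step 4: tangent flows.} Let $(Z',z')$ be any tangent flow at a remaining point $z\in G$. By density, the rescalings of $G$ subconverge to a bi-Lipschitz copy $P\ni z'$ of $\X$. By (L1) and the uniform convergence of $\NN_y$, each point of $P$ has constant Nash entropy. In the horizontal case, $P\subset Z'_0$ by \eqref{flat}.

For small $\rho$, the set $P\cap B(z',1/2)$ contains at least $c\rho^{-k}$ points that are $2C_*\rho$-separated. Apply Lemma \ref{thick} to their approximations in smooth flows. We get $e_m\to0$, so $Z'$ splits off $\R^m$ by (L2). In the vertical case $P$ contains points at all times, so $Z'$ is a static cone by (L3).
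\end{proof}

\begin{proof}[Proof of Theorem \ref{conj}]
At a point of $\MS^{n-2}_{\rm h}$, (L5) shows that each tangent flow is one of the two cylinders. The entropy at the point determines which. In particular, $\MS^{n-2}_{\rm F}$ does not meet $\MS^{n-2}_{\rm h}$. So it lies in $\MS^{n-2}_{\rm v}$ up to a null set, and is vertically rectifiable.

At a point of $\MS^{n-2}_{\rm v}$, each tangent flow is $\R^{n-4}\times(\R^4/\Gamma)\times\R$. The entropy determines $|\Gamma|$, so only finitely many models occur. At every small scale the space is therefore close to exactly one of them. The models are invariant under dilation, so the same model occurs at scales $r$ and $r'\in[r/2,r]$ once $r$ is small. Hence the tangent flow is unique.
\end{proof}

\section{Volume estimates and curvature bounds}\label{s:vol}

\subsection{Points away from the pinched set}

The next lemma says that $\Phi$ separates a selfsimilar point from other points of the stratum, whether or not these are selfsimilar. Its proof is a dimension reduction at time zero. For smooth shrinkers, compare \cite[Proposition 8.1]{LZ}.

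\begin{lem}\label{reduce}
Given $\ep,\lambda>0$, there is $\sigma=\sigma(n,Y,\ep,\lambda)>0$ with the following property. Let $x$ be $(\sigma,1)$-selfsimilar and $(k,\ep)$-singular on $[\sigma,1]$. Let $u$, of type $m\in\{k,k-2\}$, be a $\sigma$-frame at $(x,r)$ for all $r\in\DD\cap[\sigma,1]$. Let $y\in B(x,1)$ satisfy $|\Phi(y)-\Phi(x)|\le\sigma$. Suppose that one of the following holds, where in \textup{(a)--(c)} we also assume that $y$ is $(k,\ep)$-singular on $[\sigma,1]$:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $m=k$ and $|\t(y)-\t(x)|\le\sigma$;
\item $m=k\ge n-3$;
\item $m=k-2$, and $B(x,1)$ contains a $(\sigma,1)$-selfsimilar point at a time at least $\t(x)+\lambda$;
\item $m=k=n-2$ and $\t(y)=\t(x)$.
\end{enumerate}
Then $d(x,y)\le\lambda$.
\end{lem}

\begin{proof}
Suppose not. Let $\sigma\to0$ along counterexamples $x^i,y^i,u^i$, with $u^i(x^i)=0$. The limit is a Ricci shrinker space $(Z',x)$ that splits off $\R^m$, with a point $y\ne x$. It is not Euclidean, by (L6). In every case $\t(y)=0$ and $y\in\MS^k(Z')$. This follows from (L6), together with (L5) in cases (b) and (d).

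The maps $u^i$ subconverge smoothly on $\mathcal R'_{(t_4,0)}$ to a map $u$ with $\na^2u=0$ and $\partial_\t u=0$. After a fixed linear change, its gradients are orthonormal. Let $w^i\to w\in Z'_0$. Lemma \ref{base}, hypercontractivity and the Poincar\'e inequality bound $u^i$ in $L^2(\nu_{w^i;t})$ and $\na u^i$ in $L^4(\nu_{w^i;t})$, for $t_2\le t<0$. Together with (L1), this gives
\[
u^i(w^i)\to u(w):=\int u\dd\nu_{w;t},\qquad \langle u^i_j,u^i_l\rangle_{w^i;t}\to\delta_{jl}.
\]
In particular $u(y)=0$.

By the shrinker equation and $\int u\dd\nu_x=0$, the potential $f_x$ equals $|u|^2/4\tau_x$ plus a function on the cross-section. Hence $u\circ\boldsymbol\psi^s=e^{-s/2}u$ for the dilations of (L4). The points $y_s=\boldsymbol\psi^s(y)\in Z_0'$ therefore satisfy
\[
u(y_s)=0,\qquad \NN_{y_s}(e^{-s}\tau)=\NN_y(\tau),\qquad d(x,y_s)=e^{-s/2}d(x,y).
\]
Thus $d_s=d(y,y_s)>0$ for $s\ne0$. Also $d_s\to0$ as $s\to0$, since $\nu_{y_s;t}\to\nu_{y;t}$ for each $t<0$.

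Take $s\to0$ and a diagonal sequence of approximations $y^i,y_s^i$. Since $\NN_y(\tau)$ converges as $\tau\to0$, both points are $(o(1),2d_s)$-selfsimilar. Moreover, $u^i$ is an $o(1)$-frame at $(y^i,2d_s)$, and
\[
|u^i(y_s^i)-u^i(y^i)|+|\t(y^i_s)-\t(y^i)|^{1/2}=o(d_s).
\]
By Proposition \ref{coord}, this is possible only if $g_{m+1}(y^i,2d_s)\to0$. So, by (L2), some tangent flow of $Z'$ at $y$ splits off $\R^{m+1}$. In case (c) it is also a static cone, by (L3). In every case it is $(k+1)$-symmetric, which contradicts $y\in\MS^k(Z')$.
\end{proof}

\subsection{The covering theorem}

\begin{prop}\label{decomp}
Let $X\subset B(z,1)$ lie in a smooth flow, with $\t(z)-2\in\mathbb I^-$. Let $\ell:X\to(0,\ep]$ have positive infimum, and suppose that each $y\in X$ is $(k,\ep)$-singular on $[\ell(y),\ep]$. Assume one of the following:
\begin{enumerate}
\item $\ell$ is constant, and $\t$ varies by at most $\ell^2$ on $X$;
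\item $\ell$ is constant, and $k\ge n-3$;
\item $k=n-2$, and $\t$ is constant on $X$.
\end{enumerate}
Then $X$ is a finite union of sets $X_i$, with numbers $r_i$, such that, for $C=C(n,Y,\ep)$,
\[
\operatorname{diam}X_i\le6r_i,\qquad C^{-1}\inf_X\ell\le r_i\le C\inf_{X_i}\ell,\qquad \sum r_i^k\le C .
\]
\end{prop}

\begin{proof}
Take $\rho$ as in Corollary \ref{pack}, and $\sigma$ from Lemma \ref{reduce} with $\lambda=\Lambda^{-3}$. Put $\sigma'=\sigma\rho$, and let $\delta=\delta(n,Y,\ep)$ be small. By doubling, $X$ splits into boundedly many sets of diameter less than $R_0=\ep\delta$. On them $\WW_y(R_0^2/\delta)\ge-2Y$, by \eqref{ent}. We describe one round of an induction on entropy.

\textbf{Step 1: stopping balls.} Let $X'\subset X$ have diameter less than $R\le R_0$, and suppose $\WW_y(R^2/\delta)\ge W$ on $X'$. Rescale so that $R=1$. For $r\in\DD$, put
\[
A_r=\{x\in X':\ \ell(x)\le\delta r,\ \WW_x(\delta r^2)\le W+\delta\}.
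\]
These sets decrease as $r$ decreases, and they are eventually empty. If $A_1=\emptyset$, set $r(y)=1$ for all $y\in X'$. Otherwise, let $r(y)$ be the least $r\in\DD$ with $d(y,A_r)<r$. In both cases
\begin{equation}\label{far}
d(y,A_{r(y)/\Lambda})\ge r(y)/\Lambda .
\end{equation}
Let $N_r$ be a maximal $3r$-separated subset of $\{y:r(y)=r\}$. We claim that
\begin{equation}\label{content}
\sum_r\#N_r\cdot r^k\le C .
\end{equation}

\textbf{Step 2: proof of \eqref{content}.} We may assume $A_1\ne\emptyset$. For $y\in N_r$, choose $x_y\in A_r$ with $d(x_y,y)<r$. The pairs $(x_y,r)$ form an admissible family, and members of equal radius $r$ are $r$-separated. By Corollary \ref{pack}, it suffices to bound $\sum_Gr_x^k$ for a set $G$ produced by Theorem \ref{piece}. Rescale so that the theorem is applied at scale $1$. In cases (i) and (iii), the type is $m=k$.

Let $(x_y,r)\in G$, and let $G_y$ consist of the members of $G$ with radius at most $\sigma'r$. Consider the ball of radius $\sigma'r$ in $\X$ about $\Phi(y)$. In the vertical case, consider also the ball of the same radius about $\Phi(y)+(0,r^2)$. We show that one of these balls misses $\Phi(G_y)$.

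Suppose instead that they contain $\Phi(x')$ and $\Phi(x'')$, respectively, with $x',x''\in G_y$. By Theorem \ref{piece}(iii), $y$ and $x''$ lie in $B(x',\Lambda r)$. In the vertical case, $\t(x'')-\t(x')\ge r^2/2$. In cases (i) and (ii), $\ell(y)=\ell(x_y)\le\delta r$. So Lemma \ref{reduce} applies at $x'$ and scale $\Lambda r$. We use (a) in case (i), (b) or (c) in case (ii), and (d) in case (iii). It gives $d(x',y)\le r/\Lambda^2$. Since $x'\in A_{r/\Lambda}$, this contradicts \eqref{far}.

Let $p_y$ be the center of a ball that misses $\Phi(G_y)$. Then $|p_y-\Phi(x_y)|\le C_nr$. Suppose $B_\X(p_y,\sigma'r/2)$ meets $B_\X(p_{y'},\sigma'r'/2)$, with $r'\le r$. Then
\[
|\Phi(x_{y'})-p_y|\le\sigma'r/2+C_nr',
\]
so $r'\ge c_n\sigma'r$ by the choice of $p_y$. Also $d(x_y,x_{y'})\le C_nr$. By doubling, the half-size balls therefore have bounded overlap. They lie in a bounded subset of $\X$, so $\sum_Gr_x^k\le C$. This proves \eqref{content}.

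\textbf{Step 3: the entropy increases.} Assign each $y'\in X'$ to a ball $B(y,3r)$ with $y\in N_r$ and $r=r(y')$. The assigned points with $\ell(y')>\delta r/\Lambda$ form one of the final sets $X_i$, with $r_i=r$.

By \eqref{far}, the other assigned points satisfy $\WW_{y'}(\delta r^2/\Lambda^2)>W+\delta$. Split them into boundedly many sets of diameter less than $R'=\delta r/\Lambda$. On these sets $\WW_{y'}(R'^2/\delta)\ge W+\delta$, and $R'\ge\inf\ell$. So we can repeat the construction with $W+\delta$ in place of $W$.

By \eqref{content}, each round multiplies the $k$-content by at most $C$. Since $\WW\le0$, the process ends after at most $2Y/\delta+2$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Take $r_0=1$. It suffices to bound the size of a finite $r$-separated subset of $\Sigma\cap Z_t$ or of $\Sigma$. Lift it to an approximating flow. The lifts are $r/2$-separated, and by (L7) they are $(k,\ep')$-singular on $[r,\ep]$. In case (i), their times differ by at most $r^2$. So (i) and (ii) follow from Proposition \ref{decomp} with $\ell=r$, and doubling.

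For (iii) we sort points by their bad scales, as in \cite{CN}. Take $\delta$ from Corollary \ref{pack}. For each lifted point $x$, record the indices $j\le C|\log r|$ at which $\lfloor\WW_x(\Lambda^{-2j})/\delta\rfloor$ changes. There are at most $q=2Y/\delta+1$ such indices, so there are at most $C|\log r|^q$ possible records.

Fix one record. Its indices cut the scales into at most $q+1$ intervals. Remove a bounded number of scales from both ends of each interval, leaving $[R',R]$. Points with this record in a set of diameter less than $R$ are admissible at scale $R$ with radius $R'$. By Corollary \ref{pack}, they are covered by $C(R/R')^k$ balls of radius $R'$. The removed scales cost a bounded factor, by doubling. Multiplying over the intervals gives $Cr^{-k}$ points for each record.
\end{proof}

\subsection{Curvature bounds}

\begin{proof}[Proof of Theorem \ref{curv}]
Take $r_0=1$. By (L8), the points of $B(z,1)$ with $r_{\Rm}\le r<\ep_0$ lie in $\MS^{\ep_0,n-2}_{r,\ep_0}$. By Theorem \ref{cover}(ii), they are covered by $Cr^{2-n}$ balls of radius $r$. This gives the first two estimates.

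For the third, first let the flow be smooth. Apply case (iii) of Proposition \ref{decomp}, with $\ell=r_{\Rm}$, to
\[
X=B(z,1)\cap\{\t=t\}\cap\{r_{\Rm}\le\ep_0\}.
\]
The slice volume of a ball of radius $6r_i$ is at most $Cr_i^n$. Hence
\[
\int_Xr_{\Rm}^{-2}\dd V_t\le C\sum_ir_i^{-2}\,r_i^n\le C .
\]
The integrand is bounded on the rest of the ball. For a limit space, the estimate follows from (L1) and Fatou's lemma.

Finally, let a closed flow be defined on $[-T,0)$. Its entropy is bounded below, and its $d$-completion is a noncollapsed Ricci flow limit space of finite diameter \cite[Section 9]{FL1}. Cover the part with $\t\ge-T/2$ by finitely many balls of radius $\sqrt T/10$, and use $|\Rm|\le r_{\Rm}^{-2}$. The curvature is bounded on $[-T,-T/2]$, so the last two assertions follow.
\end{proof}

\end{document}
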